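\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{cond}[theorem]{Condition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{{\rm e}}
\newcommand{\bB}{\boldsymbol B}
\newcommand{\bs}{\boldsymbol\sigma}
\newcommand{\bpi}{\boldsymbol\pi}
\newcommand{\vep}{\varepsilon}
\newcommand{\indic}[1]{\mathbf 1_{\{#1\}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\id}{{\rm id}}
\newcommand{\gl}{{\rm gl}}
\newcommand{\eor}{\hfill$\blacktriangleleft$}

\begin{document}

\title[Antiferromagnets on random graphs are glasses]{Antiferromagnetic Potts models on\\ sparse random graphs are Potts glasses}
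\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the quenched antiferromagnetic $q$-state Potts model on rank-1 inhomogeneous random graphs, random regular graphs, and configuration models of graphs and hypergraphs. We prove that, for every $q$, at every temperature and for every degree distribution with finite mean, it has the same pressure as the {\em Potts glass}, in which each edge permutes the colours at random.

In particular, the maximum cut of a sparse random graph is asymptotically given by the ground state of the $\pm J$ spin glass. This confirms a prediction of Krz\c{a}ka\l a and Zdeborov\'a and the antiferromagnetic half of a conjecture of Zdeborov\'a and Boettcher. It also shows that the M\'ezard--Parisi formula can be restricted to colour-symmetric trials, which answers a question of Panchenko.

Further, the model has no first-order phase transition, and its Gibbs measure converges locally at every temperature. In zero field, the local statistics of a single sample are colour symmetric and agree with those of the glass. The proofs make no assumption on the structure of replica symmetry breaking.
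\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}
The Potts model gives one of $q$ colours to each vertex of a graph, and weighs a colouring by its number of monochromatic edges. In zero field, its law is invariant under permutations of the colours. Two questions organise the study of its thermodynamic limit. Does a typical colouring break this symmetry? Is the phase transition of first order?

For the {\em ferromagnet} on sparse random graphs, both answers tend to be positive. Giardin\`a, Giberti, van der Hofstad, Janssen and Maitra \cite{GGHJM} compute the annealed pressure on rank-1 random graphs. For $q\ge3$ and weights with finite third moment, they show that one colour takes over through a jump of the order parameter. They also ask about the quenched pressure and the nature of the quenched transition. For regular graphs, see \cite{BBC,DMSS}, and for results with general degrees, see \cite{CH}.

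\smallskip
This paper settles the two questions for the quenched model with the opposite sign, the {\em antiferromagnet}. Its ground states are the maximum $q$-cuts of the graph, and they are the proper colourings when these exist. The limiting pressure exists by interpolation \cite{BGT,CDGS,Salez}. On the Erd\H os--R\'enyi graph, it has the paramagnetic value up to a condensation threshold identified in \cite{CKPZ}. Beyond this threshold replica symmetry is broken, and the pressure is given by the M\'ezard--Parisi formula, recently proved by Panchenko \cite{P26}; see also \cite{OAI} for diluted Ising models.

Physicists analyse this regime by identifying the antiferromagnet with a spin glass. In the {\em Potts glass}, an edge $uv$ penalises the event $\sigma_u=\pi_{uv}\sigma_v$, where the $\pi_{uv}$ are independent uniform permutations. On a tree, the permutations can be removed by renaming the colours at each vertex. On a random graph they cannot, and the identification has remained conjectural. It appears in several forms:
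\begin{itemize}
\item[$\rhd$] Krz\c{a}ka\l a and Zdeborov\'a \cite{KZ} predict that the antiferromagnet and the Potts glass have the same thermodynamics.
\item[$\rhd$] Zdeborov\'a and Boettcher \cite{ZB} conjecture that, on random regular graphs, the ground-state energy of the $\pm J$ Ising model at zero magnetization does not depend on the fraction of negative bonds. This would identify the maximum cut, the spin glass and the minimum bisection.
\item[$\rhd$] Dani, Moore and Olson \cite{DMO} conjecture that ordinary and randomly permuted $q$-colouring have the same threshold.
\item[$\rhd$] Panchenko \cite[Remark 2.5]{P26} asks whether the infimum in the M\'ezard--Parisi formula can be restricted to colour-symmetric trials.
\end{itemize}
Interpolation shows that the pressure of the glass is at least that of the antiferromagnet, which gives equality in the paramagnetic phase. For $q=2$ and large degree $d$, the ground states agree to order $\sqrt d$ \cite{DMS}. Panchenko, building on \cite{BS}, outlines a proof that the {\em two-replica} overlap can be taken to be symmetric. On a sparse graph, however, the overlaps of any number of replicas contribute to the pressure, and all of them need to be controlled.

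\medskip
\paragraph{\bf Main results of this paper.}
We prove that the two models have the same pressure and the same local limit, for all temperatures, all $q$ and all degree distributions with finite mean. We also show that the antiferromagnet has no first-order transition and never breaks the colour symmetry in its local statistics. The key step is a doubling argument which shows that all multi-replica overlaps are colour symmetric at once.

\subsection{Twisted Potts models on sparse random graphs}
Throughout, we fix $q\ge2$ and an edge size $K\ge2$. Graphs correspond to $K=2$.

\medskip
\paragraph{\bf The random graphs.}
Give vertex $v\in[n]$ a number $d_v$ of half-edges. The {\em configuration model} groups the half-edges uniformly at random into edges of size $K$, leaving fewer than $K$ of them unused. Let $D_n$ be the degree of a uniformly chosen vertex.

\begin{cond}[Degree regularity]\label{cond}
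There is a random variable $D$ such that $D_n\to D$ in distribution and $\E[D_n]\to\E[D]<\infty$. When the degrees are random, we require this in probability.
\end{cond}

Our results apply to each of the following sequences $(G_n)$:
\begin{itemize}
\item[(a)] The configuration model under Condition \ref{cond}. This includes the Erd\H os--R\'enyi hypergraph, which consists of a Poisson$(dn/K)$ number of independent uniform $K$-tuples.
\item[(b)] The uniform simple $d$-regular graph.
\item[(c)] The rank-1 random graph, in which $ij$ is an edge independently with probability $w_iw_j/(\ell_n+w_iw_j)$, where $\ell_n=\sum_iw_i$. We assume that the weight $W_n$ of a uniform vertex converges in distribution to some $W$, and that $\E[W_n]\to\E[W]\in(0,\infty)$. Here $D$ is Poisson with random mean $W$.
\end{itemize}

\medskip
\paragraph{\bf The spin models.}
Let $\nu$ be a probability measure on the symmetric group $S_q$. Give each half-edge $h$ an independent permutation $\pi_h$ with law $\nu$, and let $v(h)$ be its vertex. An edge $e$ is {\em violated} by $\bs\in[q]^n$ if $\pi_h\sigma_{v(h)}$ is the same for all $h\in e$. Let $V_n(\bs)$ be the number of violated edges. For $\beta\ge0$ and $\bB\in\R^q$, define
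\begin{equation}
Z_n^\nu(\beta,\bB)=\sum_{\bs\in[q]^n}\exp\Big[-\beta V_n(\bs)+\sum_{v\in[n]}B_{\sigma_v}\Big],
\qquad U_n^\nu=\min_{\bs}V_n(\bs).
\end{equation}
The quenched Gibbs measure gives each $\bs$ a probability proportional to its summand.

The {\em antiferromagnet} is the case $\nu=\delta_\id$, and the {\em Potts glass} is the case of uniform $\nu$. For $q=K=2$, the glass is the $\pm J$ spin glass. For $q=2$ and $K\ge3$, the two models are hypergraph 2-colouring and not-all-equal satisfiability.

\subsection{Main results}
We start with the pressure and its regularity. We then state our main theorem and its consequences, and close with the local limit.

\medskip
\paragraph{\bf The nature of the phase transition.}
The existence of the limit below is essentially known \cite{BGT,CDGS,Salez}. What we need is its smoothness.

\begin{theorem}[No first-order transition]\label{thm-smooth}
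For every $\nu$, $\beta\ge0$ and $\bB\in\R^q$,
\[
\tfrac1n\log Z_n^\nu(\beta,\bB)\longrightarrow\varphi^\nu(\beta,\bB)\qquad\text{in probability},
\]
where the limit depends on the graph only through $K$ and the law of $D$. The function $\varphi^\nu$ is continuously differentiable on $(0,\infty)\times\R^q$. If $\E[D^2]<\infty$, then its gradient is locally Lipschitz.
\end{theorem}

Thus, there is no latent heat and the colour proportions never jump.

\medskip
\paragraph{\bf The antiferromagnet and the glass.}
The following is our main result:

\begin{theorem}[The antiferromagnet is a glass]\label{thm-main}
For every $\beta\ge0$, the pressure $\varphi^\nu(\beta,\boldsymbol0)$ does not depend on $\nu$. Further, $U_n^\nu/n$ converges in probability to a constant that does not depend on $\nu$.
\end{theorem}

\begin{corollary}[Cuts and colourings]\label{cor-cut}
Let $K=2$.
\begin{itemize}
\item[(a)] Let $(J_e)$ be independent signs with $\prob(J_e=-1)=p\in[\frac12,1]$. Then
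\[
{\rm MaxCut}(G_n)=\frac{|E(G_n)|}2+\frac12\max_{\bs\in\{\pm1\}^n}\sum_{uv\in E(G_n)}J_{uv}\sigma_u\sigma_v+o_\prob(n).
\]
\item[(b)] $G_n$ has a $q$-colouring with $o_\prob(n)$ monochromatic edges if and only if the randomly permuted $q$-colouring problem on $G_n$ has an assignment with $o_\prob(n)$ violated edges.
\end{itemize}
\end{corollary}

\medskip
\paragraph{\bf The M\'ezard--Parisi formula.}
Consider the Erd\H os--R\'enyi hypergraph with mean degree $d$, and put $\theta=1-\e^{-\beta}$. Following \cite{P26}, a {\em trial} consists of parameters $0<\zeta_0<\dots<\zeta_{r-1}<1$ and a measurable map $m$ from $[0,1]^r$ to the probability vectors on $[q]$. The parameters define a Ruelle probability cascade $(v_\alpha)_{\alpha\in\mathbb N^r}$. The map defines an array $m_\alpha=m(\omega_{\alpha_1},\omega_{\alpha_1\alpha_2},\dots,\omega_\alpha)$, where the $\omega$'s are independent and uniform.

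Take independent copies $m^{i,j}$ of this array, and independent Poisson variables $N$ and $N'$ with means $d$ and $d(K-1)/K$. The value of the trial is
\begin{align}\label{eq-MP}
\mathcal P={}&\E\log\sum_\alpha v_\alpha\sum_{a\in[q]}\prod_{i\le N}\Big(1-\theta\prod_{j<K}m^{i,j}_\alpha(a)\Big)\\
&-\E\log\sum_\alpha v_\alpha\prod_{i\le N'}\Big(1-\theta\sum_{a\in[q]}\prod_{j\le K}m^{i,j}_\alpha(a)\Big).\nonumber
\end{align}
By \cite[Theorem 2.4]{P26}, the zero-field pressure of the antiferromagnet equals $\inf\mathcal P$. Call a trial {\em colour symmetric} if the law of the array $(m_\alpha)_\alpha$ is invariant under $S_q$.

\begin{corollary}[Symmetric trials suffice]\label{cor-MP}
The infimum of $\mathcal P$ over colour-symmetric trials equals its infimum over all trials.
\end{corollary}

\medskip
\paragraph{\bf The local limit.}
Let $\mathcal B_r(v)$ be the ball rooted at $v$ that is formed by all edges containing a vertex at distance less than $r$ from $v$. Suppose that this ball is a tree. In the glass, there is then a unique way to rename the colours at its vertices other than $v$ so that all its edges become ordinary antiferromagnetic edges. We call this the {\em frame of the root}.

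\begin{theorem}[Local limit at all temperatures]\label{thm-local}
Fix $\beta\ge0$ and $\bB\in\R^q$, and draw $\bs$ from the Gibbs measure of the antiferromagnet. For every $r$, the empirical distribution of the coloured balls $(\mathcal B_r(v),\bs)$, $v\in[n]$, converges in probability to a deterministic law $\Lambda_r$.

If $\bB=\boldsymbol0$, then $\Lambda_r$ is invariant under permutations of the colours. It is then also the limit for the Potts glass, with colours read in the frame of the root.
\end{theorem}

\begin{remark}[No symmetry breaking]
{\rm The limit $\Lambda_r$ describes a {\em single} sample, not an average over samples. So no local observable distinguishes the colours, at any temperature. In the ordered phase of the ferromagnet this fails already for $r=0$. For random proper colourings below the condensation threshold, local convergence is studied in \cite{CEJ}.}\eor
\end{remark}

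\subsection{Discussion and open problems}\label{sec-disc}

\paragraph{\bf The doubling argument.}
Take two copies of the system, joined by a few randomly permuted edges. This costs no pressure, and the colours of the second copy can still be renamed freely. Now strengthen those joining edges that carry one particular permutation. The response is convex in the strength, and by the renaming it is the same for every permutation. Merging the two copies can only increase the pressure. Together with differentiability, this forces all permuted edges in a {\em single} copy to have the same mean energy. The difference between two such energies is a sum of squares of the asymmetries of all multi-replica overlaps, so these vanish.

\medskip
\paragraph{\bf What is borrowed.}
Lemma \ref{lem-merge} is the interpolation of Guerra and Toninelli \cite{GT}, in the diluted form of \cite{FL,BGT,Salez}. Concavity of the limit in the degree distribution is due to Salez \cite{Salez}. Playing convexity against a smooth upper bound is how the Parisi formula is shown to be differentiable \cite{P08}. Differentiability is also used in \cite{BS,P26} to obtain the symmetry of the two-replica overlap. As far as we know, the doubling argument is new.

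\medskip
\paragraph{\bf Exact colourability.}
Corollary \ref{cor-cut}(b) identifies the densities at which a linear number of violations becomes unavoidable. The conjecture in \cite{DMO} concerns colourings with no violation at all, and we do not prove it in that form.

\medskip
\paragraph{\bf Ferromagnetic bias.}
Our proof needs repulsive edges. It says nothing about $p<\frac12$ in Corollary \ref{cor-cut}(a), and hence nothing about the minimum-bisection half of the conjecture in \cite{ZB}. The maximum bisection is the subject of \cite{AL}.

\medskip
\paragraph{\bf Organisation of this paper.}
In Section \ref{sec-smooth}, we embed our models in a larger class and prove Theorem \ref{thm-smooth}. Section \ref{sec-main} contains the doubling argument and the proofs of Theorem \ref{thm-main} and Corollary \ref{cor-cut}. We prove Corollary \ref{cor-MP} in Section \ref{sec-MP}, and Theorem \ref{thm-local} in Section \ref{sec-local}.

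\section{Regularity of the pressure: Proof of Theorem \ref{thm-smooth}}\label{sec-smooth}

\subsection{Setting the stage}
We keep the edges as they are, but allow the vertices to be arbitrary finite systems. Fix $\theta\in[0,1)$. A {\em leg} shows a symbol from $\{0,1,\dots,q\}$. An edge joining $K$ legs has weight $1-\theta$ if they all show the same non-zero symbol, and weight $1$ otherwise. The inert symbol $0$ is needed only in Section \ref{sec-back}.

\begin{definition}[Gadgets and recipes]
{\rm A {\em gadget} $\psi$ has a finite set of states $s$ with weights $\psi(s)>0$, and $k_\psi\ge0$ legs. In state $s$, leg $j$ shows a prescribed symbol $a_j(s)$. The names of the states play no role. The {\em size} of the gadget is
\[
|\psi|=1+k_\psi+\Big|\log\sum_s\psi(s)\Big|.
\]
A {\em recipe} is a countably supported measure $\mu$ on gadgets such that $\|\mu\|=\sum_\psi|\mu(\psi)||\psi|<\infty$. A recipe may list the same gadget under several labels.}\eor
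\end{definition}

Given a finite collection of gadgets, order their legs uniformly at random and cut the list into consecutive blocks of size $K$. We call this the {\em uniform grouping}, and its blocks are the edges. The partition function $Z$ is the sum, over the states of all gadgets, of the product of all gadget and edge weights. We write $\la\cdot\ra$ for the Gibbs average, also over several independent replicas.

The {\em Poisson system} of a recipe $\mu$ has independent Poisson$(\mu(\psi))$ numbers of copies of each $\psi$. We put $\Phi(\mu)=\E\log Z$ for this system.

We use three elementary facts, in which $C$ depends only on $\theta$ and $K$.
\begin{itemize}
\item[(F1)] Adding or deleting an edge changes $\log Z$ by at most $|\log(1-\theta)|$.
\item[(F2)] A leg can be added to a uniform grouping by changing a bounded number of edges: append it to the list and swap it with a uniform position. Hence, two collections that differ in gadgets of total size $m$ can be coupled so that $|\log Z-\log Z'|\le Cm$. In particular, $|\Phi(\mu)-\Phi(\mu')|\le C\|\mu-\mu'\|$.
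\item[(F3)] For a fixed collection with $\ell$ legs, ${\rm Var}(\log Z)\le C\ell$. This is the Azuma--Hoeffding inequality for a uniform ordering.
\end{itemize}

\subsection{Merging increases the pressure}
\begin{lemma}[Merging]\label{lem-merge}
Consider a finite set of configurations with positive weights. Let $L=L_1\sqcup L_2$ be a set of legs, each showing a symbol that is a function of the configuration. Let $g$, $g_1$ and $g_2$ be uniform groupings of $L$, $L_1$ and $L_2$, with $g_1$ and $g_2$ independent. Then
\[
\E\log Z(g)\ge\E\log Z(g_1\cup g_2)-C|L|^{3/4},
\]
where $C$ depends only on $\theta$ and $K$.
\end{lemma}

\begin{proof}
Normalise the total weight to be $1$. Put $\ell=|L|$, $\alpha=|L_1|/\ell$ and $\delta=\ell^{-1/4}$. We may assume that $\ell$ is large. By (F1) and (F2), we may also assume that both classes have at least $\ell^{3/4}$ legs.

A {\em pattern} is an element of $\{1,2\}^K$. A {\em mixed} pattern has independent entries, each equal to $1$ with probability $\alpha$. A {\em pure} pattern is $(1,\dots,1)$ with probability $\alpha$, and $(2,\dots,2)$ otherwise.

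Let $M=\lfloor(1-\delta)\ell/K\rfloor$. To construct $g^{(m)}$, take $m$ mixed and $M-m$ pure patterns, independently. Fill them with legs drawn without replacement from the prescribed classes. By Bernstein's inequality, at least $\delta|L_i|/2\ge\sqrt\ell/2$ legs of each class stay unused, except with probability $O(\e^{-c\ell^{1/4}})$. The exceptional event is negligible, since $|\log Z|\le C\ell$. If the legs run out, we place no edges.

We can realise $g^{(m)}$ and $g^{(m+1)}$ with $M-1$ common edges. Condition on these edges, and let $\la\cdot\ra$ be their Gibbs measure. Given $k$ replicas and a word $a\in[q]^k$, let $R_i(a)$ be the fraction of the unused legs of class $i$ that show $a$ in these replicas.

Drawing the legs of the last edge with replacement causes an error $O(\ell^{-1/2})$. Up to this error, expanding the logarithm shows that an edge with pattern $(c_1,\dots,c_K)$ changes $\log Z$ on average by
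\[
-\sum_{k\ge1}\frac{\theta^k}k\Big\la\sum_{a\in[q]^k}\prod_{j=1}^KR_{c_j}(a)\Big\ra .
\]
Averaged over a mixed pattern, the product equals $(\alpha R_1(a)+(1-\alpha)R_2(a))^K$. Averaged over a pure pattern, it equals $\alpha R_1(a)^K+(1-\alpha)R_2(a)^K$, which is at least as large by convexity. Summing over $m$ gives
\[
\E\log Z(g^{(M)})\ge\E\log Z(g^{(0)})-O(\sqrt\ell).
\]

Finally, the numbers of edges of each pattern in $g^{(M)}$ and in $g$ differ by $O(\delta\ell)$ in expectation. Given these numbers, both are uniform. They can therefore be coupled to differ in $O(\delta\ell)$ edges on average. The same holds for $g^{(0)}$ and $g_1\cup g_2$, and (F1) completes the proof.
\end{proof}

\begin{proposition}[Thermodynamic limit]\label{prop-limit}
The limit $F(\mu)=\lim_n\Phi(n\mu)/n$ exists for every recipe. It satisfies
\begin{equation}\label{eq-super}
F(\mu+\mu')\ge F(\mu)+F(\mu'),\qquad F(2\mu)=2F(\mu),
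\end{equation}
and $|F(\mu)-F(\mu')|\le C\|\mu-\mu'\|$. If the gadget counts $N_n$ of a sequence of collections satisfy $\|N_n/n-\mu\|\to0$ in probability, then $\frac1n\log Z\to F(\mu)$ in probability.
\end{proposition}

\begin{proof}
The Poisson collection of $\mu+\mu'$ is the union of independent Poisson collections of $\mu$ and $\mu'$. Apply Lemma \ref{lem-merge} to their two sets of legs. With Jensen's inequality, this gives
\[
\Phi(\mu+\mu')\ge\Phi(\mu)+\Phi(\mu')-C\|\mu+\mu'\|^{3/4}.
\]
So $n\mapsto\Phi(n\mu)$ is superadditive up to an error $O(n^{3/4})$, and it is $O(n)$. The limit exists by the lemma of de Bruijn and Erd\H os \cite{dBE}, and \eqref{eq-super} follows. The Lipschitz bound comes from (F2).

Poisson counts satisfy $\E\|N_n/n-\mu\|\to0$. The last claim thus follows from (F2) and (F3).
\end{proof}

\subsection{Differentiability}
For each gadget $\psi$ in $\mu$, let $f_\psi$ be a function of its state, with $\sum_\psi\mu(\psi)\|f_\psi\|_\infty<\infty$. Let $\mu_h$ be the recipe in which the weights $\psi(s)$ are replaced by $\psi(s)\e^{hf_\psi(s)}$.

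\begin{proposition}[No corners]\label{prop-diff}
The function $h\mapsto F(\mu_h)$ is convex, and
\begin{equation}\label{eq-semi}
F(\mu_h)+F(\mu_{-h})-2F(\mu)\le2\sum_\psi\mu(\psi)\log\cosh\big(h\|f_\psi\|_\infty\big).
\end{equation}
Consequently, it is differentiable, and its derivative is the limit of the derivatives of $\Phi(n\mu_h)/n$.
\end{proposition}

\begin{proof}
Convexity holds since $\log Z$ is convex in $h$. By \eqref{eq-super},
\[
F(\mu_h)+F(\mu_{-h})\le2F\big(\tfrac12\mu_h+\tfrac12\mu_{-h}\big).
\]
The Poisson system of $n(\frac12\mu_h+\frac12\mu_{-h})$ arises from that of $n\mu$ by multiplying the weight of each gadget $v$ by $\e^{h\xi_vf_v}$, where the $\xi_v$ are independent fair signs. Averaging $Z$ over the signs multiplies it by at most $\prod_v\cosh(h\|f_v\|_\infty)$. Jensen's inequality now gives \eqref{eq-semi}.

Since $\log\cosh x\le\min(x^2/2,|x|)$, the right-hand side of \eqref{eq-semi} is $o(h)$ by dominated convergence. So the left and right derivatives at $0$ agree, and the same argument applies at every other point. Finally, when convex functions converge to a differentiable function, their derivatives converge as well.
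\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{thm-smooth}}\label{sec-back}
Put $\theta=1-\e^{-\beta}$. A vertex of degree $k$ with permutations $\pi_1,\dots,\pi_k$ is a gadget. It has states $\sigma\in[q]$ with weights $\e^{B_\sigma}$, and its leg $j$ shows $\pi_j\sigma$. Let $\mu^\nu$ be the law of this gadget when $k$ has the law of $D$ and the $\pi_j$ are independent with law $\nu$. For the configuration model, Proposition \ref{prop-limit} gives convergence to $\varphi^\nu=F(\mu^\nu)$.

The uniform regular graph is the configuration model conditioned on being simple. This event has probability bounded away from zero \cite{vdH}, so convergence in probability carries over.

For the rank-1 graph, take a Poisson$(\ell_n/2)$ number of edges, and choose their endpoints independently with probabilities $w_i/\ell_n$. Given its degrees, this multigraph is a configuration model, and Condition \ref{cond} holds with $D$ mixed Poisson. The number of edges between $i\neq j$ is Poisson with mean $x_{ij}=w_iw_j/\ell_n$. Hence the two graphs can be coupled so that the expected number of edges in which they differ is at most
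\[
C\sum_{i,j}\min(x_{ij},x_{ij}^2)+\max_iw_i=o(n).
\]
Here we use the uniform integrability of $W_n$. By (F1), the two pressures agree.

It remains to prove smoothness. To treat $\beta$ as a gadget parameter, fix any $\theta_0\in(0,1)$ and use it as the edge parameter. Give each leg an additional binary state. With weight $\e^t$ it is {\em active} and shows its usual symbol, and with weight $1$ it shows $0$. Call the resulting recipe $\mu(t,\bB)$.

Summing over the additional states produces a factor $1+\e^t$ per leg, and leaves edges with parameter
\[
1-\e^{-\beta(t)}=\theta_0\Big(\frac{\e^t}{1+\e^t}\Big)^K .
\]
Thus,
\[
F(\mu(t,\bB))=\varphi^\nu(\beta(t),\bB)+\E[D]\log(1+\e^t).
\]
The left-hand side is convex in $(t,\bB)$. Along any line, it is of the form in Proposition \ref{prop-diff}, with $\|f_\psi\|_\infty\le C(1+k_\psi)$. It is therefore differentiable, and hence continuously differentiable. If $\E[D^2]<\infty$, then \eqref{eq-semi} bounds its second differences by $Ch^2$, so its gradient is Lipschitz.

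Since $t\mapsto\beta(t)$ is a diffeomorphism onto $(0,-\log(1-\theta_0))$ and $\theta_0$ is arbitrary, the theorem follows. \qed

\section{The antiferromagnet and the glass: Proof of Theorem \ref{thm-main}}\label{sec-main}

In this section, no gadget uses the symbol $0$. For $\bpi=(\pi_1,\dots,\pi_{k_\psi})$, let $\psi^{\bpi}$ be the gadget whose leg $j$ shows $\pi_ja_j(s)$. A recipe is {\em symmetric} if, for every $\tau\in S_q$, it is invariant under $\psi\mapsto\psi^{(\tau,\dots,\tau)}$. The recipe $\mu^\gl$ arises from $\mu$ by replacing each $\psi$ by $\psi^{\bpi}$, with independent uniform $\pi_j$. It is always symmetric. We prove the following general form of the theorem:

\begin{theorem}[From global to local symmetry]\label{thm-gauge}
If $\mu$ is symmetric, then $F(\mu^\gl)=F(\mu)$.
\end{theorem}

\subsection{Stubs and probes}
We introduce two auxiliary gadgets. The {\em stub} has one leg and states $a\in[q]$ of weight $1$. For $\tau\in S_q$, the {\em probe} $P_\tau$ has two legs and states $(a,b)\in[q]^2$ of weight $1-\frac12\indic{a=\tau b}$. In both cases, the legs show the state. Define the symmetric recipe
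\[
\varrho=\delta_{\rm stub}+\frac1{q!}\sum_{\tau\in S_q}\delta_{P_\tau}.
\]

Fix $\vep>0$ and a finitely supported symmetric recipe $\mu'$. Put $\mu=\mu'+\vep\varrho$, and let $\mathcal S_n$ be the Poisson system of $n\mu$. By stubs and probes we always mean those that come from $\vep\varrho$.

Given $k$ replicas of $\mathcal S_n$ and $b\in[q]^k$, let $R_k(b)$ be the fraction of stubs that show the word $b$ in these replicas. This is the $k$-replica overlap. We let $S_q$ act on words letter by letter.

Stubs allow us to express all insertions in terms of the single system $\mathcal S_n$. For a gadget $\psi$ with $k$ legs, put
\[
\widehat\psi(b_1,\dots,b_k)=\sum_s\psi(s)\indic{a_j(s)=b_j\text{ for all }j}.
\]
Write $\mathcal S_n+\psi$ for the system with one extra copy of $\psi$, added before the legs are grouped.

\begin{lemma}[Insertion]\label{lem-insert}
The law of $\mathcal S_n+\psi$ is within $o(1)$, in total variation, of that of the following system. Choose $k$ distinct stubs of $\mathcal S_n$ uniformly, and let a copy of $\psi$ take over their legs. This multiplies $Z$ by $\la\widehat\psi(b_1,\dots,b_k)\ra$, where $b_1,\dots,b_k$ are the states of the chosen stubs. One coupling works for all gadgets with $k$ legs.
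\end{lemma}

\begin{proof}
The description is exact if $\mathcal S_n$ is replaced by the system with $k$ extra stubs. Adding $k$ to a Poisson$(n\vep)$ variable changes its law by $o(1)$ in total variation.
\end{proof}

\subsection{The doubling argument}
\begin{proposition}[All overlaps are colour symmetric]\label{prop-sym}
For every $k\ge1$ and $\tau\in S_q$,
\[
\lim_{n\to\infty}\E\Big\la\sum_{b\in[q]^k}\big(R_k(b)-R_k(\tau b)\big)^2\Big\ra=0 .
\]
\end{proposition}

\begin{proof}
Let $\mu_{\tau,h}$ be the recipe obtained from $\mu$ by multiplying the weights of one quarter of the probes $P_\tau$ by $\exp(h\indic{a=\tau b})$. By Proposition \ref{prop-diff}, the derivative
\[
u_\tau=\frac{d}{dh}F(\mu_{\tau,h})\Big|_{h=0}
\]
exists. In the first four steps, we show that it does not depend on $\tau$.

\smallskip
\noindent{\bf Step 1: The doubled system.}
Each leg now belongs to class $1$ or class $2$, and legs are grouped into edges uniformly {\em within each class}. The gadgets are the following:
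\begin{itemize}
\item[$\rhd$] for $i=1,2$, an independent Poisson collection of $n(\mu'+\vep\delta_{\rm stub})$, all of whose legs have class $i$;
\item[$\rhd$] for each $\pi\in S_q$, a Poisson$(2n\vep/q!)$ number of probes $P_\pi$, each leg of which has an independent uniform class.
\end{itemize}
Call a probe {\em marked} if it is of type $P_\tau$, its first leg has class $1$ and its second leg has class $2$. Multiply the weights of the marked probes by $\exp(h\indic{a=\tau b})$. Let $g_n^\tau(h)=\frac1{2n}\E\log Z$ for this system. This function is convex in $h$.

\smallskip
\noindent{\bf Step 2: Renaming.}
We claim that $g_n^\tau=g_n^\id$. Apply $\tau$ to the symbols of all legs of class $2$. No edge weight changes, since each edge lies within one class. The collection of class $2$ keeps its law, since $\mu'$ is symmetric. For each choice of the classes of the two legs, the types of the probes are permuted among themselves, and all types have the same intensity. Finally, the marked probes become probes of type $P_\id$, with the factor $\exp(h\indic{a=b})$. This proves the claim, and we write $g_n$ for the common function.

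\smallskip
\noindent{\bf Step 3: Upper bound.}
Condition on the gadgets, and apply Lemma \ref{lem-merge} to the two classes of legs. Once the classes are merged, we have the Poisson system of $2n\mu_{\tau,h}$. Hence,
\begin{equation}\label{eq-upper}
\limsup_{n\to\infty}g_n(h)\le F(\mu_{\tau,h})\qquad\text{for all }h\in\R\text{ and }\tau\in S_q.
\end{equation}

\smallskip
\noindent{\bf Step 4: Lower bound at $h=0$.}
A probe of uniform type can be built from two {\em halves}. Each half is a copy of the stub gadget and carries an independent uniform permutation. The halves are joined by an edge of size $2$ with parameter $\frac12$, to which each half shows its permuted state. In the doubled system, the halves have independent uniform classes, and they are paired uniformly at random regardless of class.

Condition on everything except this pairing. Apply Lemma \ref{lem-merge} to the halves, with edge size $2$ and parameter $\frac12$. It shows that pairing the halves within each class instead raises $\E\log Z$ by at most $O(n^{3/4})$.

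After this change, the two classes are disconnected. Each contains a Poisson collection of $n(\mu'+\vep\delta_{\rm stub})$, together with $n\vep+O(\sqrt n)$ probes of uniform type. By (F2) and Proposition \ref{prop-limit},
\begin{equation}\label{eq-lower}
\liminf_{n\to\infty}g_n(0)\ge F(\mu).
\end{equation}
Convexity gives $g_n(h)+g_n(-h)\ge2g_n(0)$. We bound $g_n(h)$ by \eqref{eq-upper} with $\tau$, and $g_n(-h)$ by \eqref{eq-upper} with the identity. Together with \eqref{eq-lower}, this yields
\[
F(\mu_{\tau,h})+F(\mu_{\id,-h})\ge2F(\mu)\qquad\text{for all }h\in\R.
\]
Equality holds at $h=0$, so the derivative of the left-hand side vanishes there. Thus,
\begin{equation}\label{eq-u}
u_\tau=u_\id .
\end{equation}

\smallskip
\noindent{\bf Step 5: A sum of squares.}
By Proposition \ref{prop-diff}, $u_\tau$ is the limit of the derivatives at finite $n$. By the Mecke formula, such a derivative equals $\vep/(4q!)$ times the mean Gibbs probability of $\{a=\tau b\}$ at the extra probe in $\mathcal S_n+P_\tau$.

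Let $x_\tau=\la\indic{b_1=\tau b_2}\ra$, where $b_1,b_2$ are the states of two distinct uniform stubs of $\mathcal S_n$. By Lemma \ref{lem-insert},
\[
u_\tau=\frac{\vep}{4q!}\lim_{n\to\infty}\E\Big[\frac{x_\tau/2}{1-x_\tau/2}\Big]
=\frac{\vep}{4q!}\lim_{n\to\infty}\sum_{k\ge1}2^{-k}\E[x_\tau^k].
\]
Writing the power with $k$ replicas and averaging over the two stubs gives
\[
\E[x_\tau^k]=\E\Big\la\sum_{b\in[q]^k}R_k(\tau b)R_k(b)\Big\ra+o(1),
\]
uniformly in $k$. Therefore,
\[
u_\id-u_\tau=\frac{\vep}{8q!}\lim_{n\to\infty}\sum_{k\ge1}2^{-k}\,\E\Big\la\sum_{b\in[q]^k}\big(R_k(b)-R_k(\tau b)\big)^2\Big\ra .
\]
The left-hand side is zero by \eqref{eq-u}, and every term on the right is non-negative.
\end{proof}

\subsection{Twisting the legs: Proof of Theorem \ref{thm-gauge}}
We first show that inserting $\psi$ or $\psi^{\bpi}$ has the same effect.

\begin{lemma}[Twists are invisible]\label{lem-invisible}
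For $\mathcal S_n$ as above, every gadget $\psi$ and every $\bpi$,
\[
\E\log Z(\mathcal S_n+\psi^{\bpi})-\E\log Z(\mathcal S_n+\psi)\longrightarrow0 .
\]
\end{lemma}

\begin{proof}
Let $k=k_\psi$. Choose $k$ distinct uniform stubs, and let $Y_{\bpi}$ be the Gibbs average of $\widehat{\psi^{\bpi}}$ evaluated at their states. Write $Y$ for the case where all $\pi_j$ are the identity. Under the same grouping, the two log-partition functions differ by a bounded amount. So, by Lemma \ref{lem-insert}, it suffices to show that $\E\log Y_{\bpi}-\E\log Y\to0$.

Given the states of all other gadgets, a stub takes each value with probability at least $(1-\theta)/q$. Hence $Y_{\bpi}$ and $Y$ lie in a fixed compact subset of $(0,\infty)$. By the Weierstrass theorem, it is enough to compare their moments. With $m$ replicas,
\[
\E[Y_{\bpi}^m]=\E\Big\la\sum_{b_1,\dots,b_k\in[q]^m}\ \prod_{j=1}^kR_m(\pi_jb_j)\prod_{l=1}^m\widehat\psi(b_1^l,\dots,b_k^l)\Big\ra+o(1).
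\]
By Proposition \ref{prop-sym}, we can replace each $R_m(\pi_jb_j)$ by $R_m(b_j)$ at a cost $o(1)$. This gives $\E[Y^m]+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-gauge}]
Since $F$ is Lipschitz and orbits under $S_q$ are finite, we may assume that $\mu$ has finite support. For $t\in[0,1]$, let
\[
\mu(t)=(1-t)\mu+t\mu^\gl+\vep\varrho ,
\]
and let $\mathcal S_n(t)$ be the Poisson system of $n\mu(t)$. Differentiating the Poisson probabilities gives
\[
\frac{d}{dt}\frac{\Phi(n\mu(t))}n=\sum_\psi\mu(\psi)\,\E\big[\log Z(\mathcal S_n(t)+\psi^{\bpi})-\log Z(\mathcal S_n(t)+\psi)\big],
\]
where $\bpi$ is uniform. The right-hand side is bounded uniformly in $t$ and $n$. It tends to zero for every $t$ by Lemma \ref{lem-invisible}, because $(1-t)\mu+t\mu^\gl$ is symmetric.

By dominated convergence, $F(\mu^\gl+\vep\varrho)=F(\mu+\vep\varrho)$. Now let $\vep\searrow0$.
\end{proof}

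\subsection{Conclusion of the proofs of Theorem \ref{thm-main} and Corollary \ref{cor-cut}}
For $\bB=\boldsymbol0$, the recipe of the antiferromagnet is symmetric, and twisting it uniformly gives the recipe of the glass. So the two pressures agree by Theorem \ref{thm-gauge}.

To reach a general $\nu$, we show that twisting the legs of any system by independent permutations, of any law, does not lower the pressure. Sort the legs into classes according to their permutation. By Lemma \ref{lem-merge}, applied at most $q!$ times, grouping the legs within each class raises $\E\log Z$ by at most $o(n)$. When all legs of an edge carry the same permutation, it has no effect.

The resulting grouping is uniform up to $O(\sqrt n)$ edges on average. Indeed, take a uniform grouping and give independent classes to its {\em edges}. Given the class sizes, this has the same law as the grouping within classes. The class sizes in the two constructions differ by $O(\sqrt n)$, and (F2) applies.

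Twisting by $\nu$, and then once more uniformly, gives the glass. We conclude that
\[
\varphi^{\delta_\id}(\beta,\boldsymbol0)\le\varphi^\nu(\beta,\boldsymbol0)\le\varphi^{\rm unif}(\beta,\boldsymbol0)=\varphi^{\delta_\id}(\beta,\boldsymbol0).
\]
For the ground states, note that
\[
-\beta U_n^\nu\le\log Z_n^\nu(\beta,\boldsymbol0)\le-\beta U_n^\nu+n\log q .
\]
Divide by $\beta n$, and let $n\to\infty$ and then $\beta\to\infty$. This proves Theorem \ref{thm-main}.

Corollary \ref{cor-cut}(b) is now immediate. For (a), let $q=2$ and let $\nu$ give mass $s\in[0,\frac12]$ to the transposition, where $2s(1-s)=1-p$. Put $J_e=-1$ when the two permutations on $e$ agree, which has probability $p$, and $J_e=1$ otherwise. Then
\[
U_n^\nu=\frac{|E(G_n)|}2-\frac12\max_{\bs}\sum_{uv\in E(G_n)}J_{uv}\sigma_u\sigma_v,
\]
while $U_n^{\delta_\id}=|E(G_n)|-{\rm MaxCut}(G_n)$. \qed

\section{Symmetric trials: Proof of Corollary \ref{cor-MP}}\label{sec-MP}

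For a trial, let $\mathcal P^\gl$ be defined as in \eqref{eq-MP}, but with each array $m^{i,j}$ relabelled by its own independent uniform permutation, the same for all $\alpha$. This is the M\'ezard--Parisi functional of the Potts glass.

By \cite[Theorem 2.3]{P26}, for any bounded random interaction on a finite alphabet, the lower limit of the expected pressure is at least the infimum of the corresponding functional. In our case, the finite-volume pressures are uniformly integrable, so their expectations converge. With Theorem \ref{thm-main} and \cite[Theorem 2.4]{P26}, we obtain
\begin{equation}\label{eq-MPgl}
\inf\mathcal P^\gl\le\varphi^{\rm unif}(\beta,\boldsymbol0)=\varphi^{\delta_\id}(\beta,\boldsymbol0)=\inf\mathcal P .
\end{equation}

It remains to approximate each value of $\mathcal P^\gl$ by values of $\mathcal P$ at colour-symmetric trials. Given a trial, add a new first level with parameter $\zeta\in(0,\zeta_0)$, and use the map
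\[
(\omega,\omega_1,\dots,\omega_r)\mapsto\pi(\omega)\,m(\omega_1,\dots,\omega_r),
\]
where $\pi(\omega)$ is uniform on $S_q$ when $\omega$ is uniform. The new trial is colour symmetric.

By the recursive formula for Ruelle cascades \cite[Theorem 2.9]{Pbook}, each of the two terms of \eqref{eq-MP} for the new trial has the form
\[
\E\Big[\frac1\zeta\log\E_\pi\big[\e^{\zeta Y}\big]\Big].
\]
Here $Y$ is the corresponding term of $\mathcal P^\gl$, conditioned on the Poisson count and on the permutations, and $\E_\pi$ averages over the permutations. Since $|Y|$ is at most $\log q$ plus $\beta$ times the Poisson count, the expression converges to $\E[Y]$ as $\zeta\searrow0$.

So the infimum of $\mathcal P$ over colour-symmetric trials is at most $\inf\mathcal P^\gl$, and \eqref{eq-MPgl} completes the proof. \qed

\section{The local limit: Proof of Theorem \ref{thm-local}}\label{sec-local}

We first consider the configuration model. By the usual exploration argument, it converges locally in probability to a Galton--Watson hypertree; see \cite{vdH} for $K=2$.

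Fix a finite rooted hypertree $T$. Let $f$ be an isomorphism-invariant function of a coloured ball, with $|f|\le1$, that vanishes unless the ball is isomorphic to $T$. Put $f_v=f(\mathcal B_r(v),\bs)$. It suffices to prove that $X_n=\frac1n\sum_vf_v$ converges in probability to a constant, and to compare the constants for the two models.

We cannot perturb all balls at once within our class of systems. Instead, we turn a sparse random sample of balls into gadgets.

\medskip
\paragraph{\bf Balls as gadgets.}
Let $\Delta$ be the maximal degree in $T$. Explore $\mathcal B_r(v)$ in breadth-first order, but reveal the edges at a vertex only if its degree is at most $\Delta$. The revealed part $A(v)$ has a bounded number of edges. It determines whether $\mathcal B_r(v)$ is isomorphic to $T$, and in that case it equals $\mathcal B_r(v)$.

Let $\mathcal V$ contain each vertex independently with probability $\vep$, and reveal $A(v)$ for all $v\in\mathcal V$. Given the revealed edges, the other half-edges are grouped uniformly. Call $v\in\mathcal V$ {\em good} if $A(v)$ is a tree that shares no vertex with any other $A(u)$, $u\in\mathcal V$. By local convergence, at most $(\vep\delta_\vep+o_\prob(1))n$ vertices of $\mathcal V$ are not good, where $0<\delta_\vep\to0$ as $\vep\searrow0$.

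Each good $A(v)$ is a gadget. Its states are its colourings, its weights are their Boltzmann weights, and its legs are its unrevealed half-edges. We return all other revealed half-edges to the uniform grouping, and treat the remaining vertices as before. By (F1) and (F2), this changes $\log Z$ by $O(\vep\delta_\vep n)+o_\prob(n)$.

By local convergence and the uniform integrability of the degrees, the gadget counts divided by $n$ converge in norm to a recipe $\mu^\vep$. For good $v$, the quantity $f_v$ is a function of the state of the gadget $A(v)$. Let $\mu^\vep_h$ be the corresponding perturbed recipe. Proposition \ref{prop-limit} gives, for $|h|\le1$,
\begin{equation}\label{eq-sample}
\frac1n\log\Big\la\exp\Big(h\sum_{v\in\mathcal V}f_v\Big)\Big\ra=F(\mu^\vep_h)-F(\mu^\vep)+O(\vep\delta_\vep)+o_\prob(1).
\end{equation}

The same formula holds for the uniform regular graph, by conditioning. It also holds for the rank-1 graph, by the coupling in Section \ref{sec-back}. Indeed, changing $o(n)$ edges changes both $\log Z$ and $\sum_{v\in\mathcal V}f_v$ by $o(n)$, as the degrees in $T$ are bounded.

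\medskip
\paragraph{\bf Convergence.}
The perturbed gadgets have total intensity at most $\vep$. By Proposition \ref{prop-diff}, there is a number $x_\vep$ such that
\begin{equation}\label{eq-xeps}
0\le F(\mu^\vep_h)-F(\mu^\vep)-\vep hx_\vep\le\vep h^2 .
\end{equation}
Take $h=\pm\sqrt{\delta_\vep}$ in \eqref{eq-sample} and \eqref{eq-xeps}, and apply Markov's inequality under the Gibbs measure. With probability tending to one,
\[
\Big|\frac1{\vep n}\sum_{v\in\mathcal V}f_v-x_\vep\Big|\le C\sqrt{\delta_\vep},
\]
where $C$ does not depend on $\vep$. Since $\mathcal V$ is independent of $(G_n,\bs)$, the sample average differs from $X_n$ by $o_\prob(1)$.

The variable $X_n$ does not depend on $\vep$. It follows that $x_\vep$ has a limit $x(f)$ as $\vep\searrow0$, and that $X_n\to x(f)$ in probability. The same proof applies to the glass, with $f$ evaluated in the frame of the root.

\medskip
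\paragraph{\bf Symmetry, and comparison with the glass.}
Let $\bB=\boldsymbol0$. The substitution $\sigma_v\mapsto\tau\sigma_v$ for all $v$ preserves the law of the antiferromagnet. Combined with $\pi_h\mapsto\pi_h\tau^{-1}$, it preserves the law of the glass, and it applies $\tau$ to all colours in the frame of the root. Since the limits are deterministic, $x(f)=x(f\circ\tau)$ in both models. Thus both limit laws are invariant under $S_q$, and it suffices to compare them for invariant $f$.

For such $f$, the recipe $\mu_h^\vep$ of the antiferromagnet is symmetric. In the glass, write the state of each good $A(v)$ in the frame of its root. Its internal edges are then ordinary edges, and its legs carry independent uniform permutations. So the recipe of the glass is exactly $(\mu_h^\vep)^\gl$.

By Theorem \ref{thm-gauge}, the function $h\mapsto F(\mu^\vep_h)$ is the same for the two models. Hence, so are $x_\vep$ and $x(f)$. \qed

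\end{document}
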